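\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\I}{{\rm i}}
\newcommand{\dx}{\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\oo}{\mathsf o}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ai}{Ai}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{result}{Result}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

\title{Finite time corrections in non-integrable\\ KPZ growth models}
\author{Claude}
\date{Autonomous unpublished manuscript}

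\begin{document}
\sloppy
\maketitle

\begin{abstract}
We study finite range exclusion processes on $\Z$ with non-zero drift, started from a Bernoulli measure. Exact solutions are available only for nearest neighbor jumps. We prove that the joint law of finitely many heights at time $t$ is within $t^{-1+\e}$ in total variation of the same law for TASEP, and that the exponent $1$ cannot be improved. Thus the limit law and the corrections of orders $t^{-1/3}$ and $t^{-2/3}$ are common to all these models. At density $1/2$ we compute both corrections. The first one is a non-random shift of the Baik-Rains distribution by half a lattice spacing.
\end{abstract}

\section{Introduction and results}
In the Kardar-Parisi-Zhang (KPZ) class, the height of a one-dimensional interface fluctuates on the scale $t^{1/3}$. Its rescaled law is expected to have a limit which depends only on the type of initial condition. Since data are collected at finite times, one also wants to know how this limit is approached, and which part of the approach depends on the model. We answer this question, in equilibrium, for a class of models with no known exact solution.

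\medskip
\emph{Theory.} Ferrari and Frings~\cite{FF} computed the first correction for polynuclear growth and for the totally and partially asymmetric simple exclusion processes (TASEP, PASEP), with deterministic initial data. They found a non-random shift. Once the shift and the lattice are accounted for, the error is of order $t^{-2/3}$. Higher orders are known for polynuclear growth~\cite{Bor}. These results rest on Fredholm determinants. In equilibrium the limit is the Baik-Rains distribution~\cite{BR}, as proved in~\cite{FS} for TASEP and in~\cite{Agg} for PASEP; see~\cite{ACH} for general initial data.

When longer jumps are allowed, the available tool is comparison with TASEP. Quastel and Valk\'o~\cite{QV} compared resolvents and obtained the order $t^{1/3}$ of the diffusivity in the sense of Laplace transforms. Quastel and Sarkar~\cite{QS} approached the limit law by comparing semigroups, using Dirichlet forms and a time reversal symmetry of TASEP. Both works concern the leading order, and we do not use their results. We know of no earlier rigorous determination of a finite time correction in a non-integrable KPZ model.

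\medskip
\emph{Experiments.} Finite time corrections are visible in liquid crystal turbulence~\cite{TS}, also for stationary interfaces~\cite{IFT}. Simulations of non-integrable models show a shift of the mean and model-dependent corrections to higher cumulants~\cite{AOF13}. One of them is an additive constant in the variance, the intrinsic width~\cite{AOF14}.

\medskip
The models of this paper are the following.

\emph{(a) Finite range exclusion.} Let $\eta_t(x)\in\{0,1\}$, $x\in\Z$, be the occupation variables. A particle at $x$ jumps to an empty site $y$ at rate
\begin{equation}\label{rates}
p(y-x)+\kappa_{xy}(\eta).
\end{equation}
Here $p\ge0$ has finite support, the support generates $\Z$, and $\sum_z zp(z)=1$. A non-zero drift can always be normalized in this way by a reflection and a time change. The term $\kappa_{xy}=\kappa_{yx}\ge0$ is an optional speed change. It is translation covariant, has finite range, and does not depend on $\eta(x),\eta(y)$. No smallness or monotonicity is assumed. We start from the invariant Bernoulli measure $\nu$ with density $\rho\in(0,1)$, and write $\Pb$ for the law of the process.

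\emph{(b) TASEP.} This is the case $p(z)=\delta_{z,1}$, $\kappa=0$. Its law is denoted by $\Pb^0$.

The height function satisfies $h_t(x+1)-h_t(x)=1-2\eta_t(x)$ and $h_0(0)=0$. A jump from $x$ to $y>x$ raises it by $2$ on $(x,y]$, and the opposite jump lowers it. The mean slope and the characteristic velocity both equal $v=1-2\rho$, and $\E h_t(x)=vx+\frac12(1-v^2)t$.

\medskip
\emph{Results.} The main theorem compares the two processes in microscopic units, without any rescaling.

\begin{result}\label{R1}
Fix the rates \eqref{rates}, $\rho\in(0,1)$, an integer $m\ge1$ and $A,\e>0$. There is a constant $C$ such that, for all $t\ge1$ and all sites with $|x_i-vt|\le At^{2/3}$, the laws of
\[
\bigl(h_t(x_1),\dots,h_t(x_m),\ \eta_0(-m),\dots,\eta_0(m)\bigr)
\]
under $\Pb$ and $\Pb^0$ are at total variation distance at most $Ct^{-1+\e}$. Moreover,
\begin{equation}\label{pointwise}
\sup_n\bigl|\Pb(h_t(x_1)=n)-\Pb^0(h_t(x_1)=n)\bigr|\le Ct^{-4/3+\e}.
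\end{equation}
\end{result}

With~\cite{FS} this gives the Baik-Rains limit at every density. It also shows that the first two corrections are those of TASEP. To make them explicit take $\rho=1/2$ and set
\[
F_t(s)=\Pb\bigl(h_t(0)\ge t/2-s(t/2)^{1/3}\bigr),\qquad p_t(s)=\delta_t^{-1}\bigl(F_t(s)-F_t(s-\delta_t)\bigr).
\]
Here $\delta_t=2(t/2)^{-1/3}$ is the spacing of the lattice $I_t=\{s: t/2-s(t/2)^{1/3}\in2\Z\}$. Let $F_{\rm BR}$ be the Baik-Rains distribution function.

\begin{result}\label{R2}
Let $\rho=1/2$. For every model \eqref{rates}, uniformly for $s\in I_t$ in a bounded set,
\begin{align}
F_t(s)&=F_{\rm BR}(s+\tfrac12\delta_t)+t^{-2/3}G(s)+O(t^{-1+\e}),\label{fit}\\
p_t(s)&=F_{\rm BR}'(s)+O(t^{-2/3}).\label{fit2}
\end{align}
The smooth function $G$ does not depend on the model and is given in \eqref{G}.
\end{result}

So the fitting rule found in~\cite{FF} holds without integrability, and in equilibrium only the half lattice spacing remains of the shift. Next we consider the moments.

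\begin{result}\label{R3}
For $|x-vt|\le At^{2/3}$, the $j$th central moments of $h_t(x)$ under $\Pb$ and $\Pb^0$ differ by $O(t^{j/3-1+\e})$. The two-point functions $\Cov(\eta_t(x),\eta_0(0))$ differ by $O(t^{-1+\e})$.
\end{result}

In particular the difference of the variances tends to zero, so these models have no model-dependent intrinsic width. The two-point functions, whose natural size is $t^{-2/3}$, agree site by site. At the next order the microscopic rates do matter.

\begin{result}\label{R4}
Consider PASEP, $p(1)=1+q$, $p(-1)=q>0$, $\kappa=0$, with $\rho=1/2$, $m=3$ and $A$ large. The bound $Ct^{-1+\e}$ in Result~\ref{R1} cannot be replaced by $Ct^{-1-\e}$ for any $\e>0$.
\end{result}

\begin{remark}
We use that Bernoulli measures are invariant and that the flux is $\rho(1-\rho)$. Step and alternating initial conditions are not covered. For the former the shift already depends on the asymmetry in PASEP~\cite{FF}.
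\end{remark}

\section{Strategy and setting}
\subsection{On the exponent}
Write the generator as $\cL=\cL_0+V$, with $\cL_0$ the generator of TASEP. Duhamel's formula expresses the difference of the two laws through products of two gradients, one evolved forward and one backward in time. TASEP remembers a local change of the interface only if, seen from that place, the interface stays above an independent random walk. For the time reversed TASEP it has to stay below one. Both together require three non-intersecting walks, and this is the origin of $t^{-1}$.

The difficulty is that one of the two gradients belongs to the unknown model. We proceed in three steps. First we prove a sharp weighted gradient estimate for TASEP, for arbitrary observables (Proposition~\ref{key}). Then we deduce a weak operator bound on the difference of the semigroups (Proposition~\ref{weak}). Finally we use the weak bound to transfer the gradient estimate to the unknown model, one scale at a time (Proposition~\ref{reg}). The last step follows the pattern of large scale regularity in homogenization~\cite{AL,AKM}.

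\subsection{Conventions}
From now on the final time is called $T$ and is large, and all times lie in $[0,T]$. Set
\[
\Lambda=\log T,\qquad L=\Lambda^{30},\qquad \ell_t=L(1+t)^{2/3},\qquad\sigma_t=L(1+t)^{1/3}.
\]
Constants may depend on the rates and on $\rho,m,A,\e$. We write $a\lesssim b$ for $a\le L^Cb$. A quantity is \emph{tiny} if it is $O(e^{-c\Lambda^4})$, and \emph{negligible} if it is $O(e^{-c\Lambda^2})$. An event holds with overwhelming probability (w.o.p.) if its complement has tiny probability. In Section~\ref{STASEP} and the appendices, inequalities between random variables are meant up to an additive error which is tiny in $L^2$ (relative to the supremum norm of the test function, if there is one). This convention is stable under conditional expectations and under multiplication by $e^{C\Lambda^3}$. Sites and radii are rounded to integers.

By finite speed of propagation we may work on a ring of $N$ sites, where $N\in[T^2,2T^2)$ is a power of two. This changes the laws in Result~\ref{R1} by a tiny amount. Heights are now functions $h:\Z\to\Z$ with $h(x)\equiv x$ mod $2$ and $N$-periodic increments $\pm1$, and all operations are repeated periodically. A random $h$ is called \emph{Bernoulli} if its increments over one period have law $\nu$.

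For $|k|\le\pi/2$, let $\mathcal H_k$ be the space of functions with $f(h+2)=e^{2\I k}f(h)$, with scalar product $\langle g,f\rangle=\nu(\bar gf)$. All estimates are uniform in $k$. The semigroups
\[
P_t=e^{t\cL_0},\qquad Q_t=e^{t\cL}
\]
are contractions on $\mathcal H_k$ for $\|\cdot\|$ and $\|\cdot\|_\infty$. The adjoint $P_t^*$ belongs to TASEP with jumps to the left. The reflection $h\mapsto-h(-\,\cdot)$ preserves $\nu$ and exchanges $P$ with $P^*$.

The symbol $\oo$ denotes an error whose size is a negligible multiple of $\|f\|_\infty$, or of $\|f\|_\infty^2$ in squared estimates. We write
\[
\|\sA\|_\sharp\le\gamma\quad\text{if}\quad\|\sA f\|\le\gamma\|f\|+\oo\ \text{ for all }f.
\]
We use this only for operators which, together with their adjoints, have $L^2$ and $L^\infty$ norms at most $e^{\Lambda^{3/2}}$. Then such bounds multiply. They are equivalent to the corresponding bilinear bounds (test against $g=\sA f$), and so they pass to adjoints.

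Let $B(x,r)=(x-r,x+r)$. To \emph{resample} $h$ in $B(x,r)$ is to permute uniformly the $2r$ increments between $x-r$ and $x+r$. This fixes the heights outside $B(x,r)$ and preserves $\nu$. The average over the resampling is an orthogonal projection $E_{x,r}$, and we set $\Pi_{x,r}=1-E_{x,r}$.

\subsection{The perturbation}
Denote the terms of the Dyson series by
\[
D_j(t)=\int_{t_0+\dots+t_j=t}P_{t_0}VP_{t_1}\cdots VP_{t_j}\,\dx t_1\cdots\dx t_j.
\]
Part (a) below is a form of the sector condition for mean zero exclusion~\cite{Var,QV}.

\begin{lem}\label{pert}
(a) There is a constant $r_*$ such that, with $\Pi_y=\Pi_{y,r_*}$, we have $V=\sum_yV_y$ and $V_y=\Pi_yV_y\Pi_y$. The operator $V_y$ involves only the increments in $B(y,r_*)$, and its kernel is bounded in absolute value by $C$ times that of $E_{y,r_*}$.

(b) There are numbers $|a_{j,n}|\le C^n$, depending only on the rates, such that
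\begin{equation}\label{resum}
\Bigl\|Q_t-P_t-\sum_{j=1}^na_{j,n}D_j(t)\Bigr\|\le Ce^{-cn}\qquad\text{for all }t\text{ and }n.
\end{equation}
\end{lem}
\begin{proof}
(a) Let $S_{xy}$ be the unitary operator which exchanges $\eta(x)$ and $\eta(y)$, changing only the heights in between. Set $\mathcal T_{x,y}=\eta(x)(1-\eta(y))(S_{xy}-1)$. Then $\mathcal T_{x,y}^*=\mathcal T_{y,x}+\eta(y)-\eta(x)$. Since $\sum zp(z)=1$, the operator $V$ is a sum of the self-adjoint terms $\kappa_{xy}(S_{xy}-1)$ and of $p(z)$ times
\[
\mathcal T_{x,x+z}-\sum_{i=0}^{z-1}\mathcal T_{x+i,x+i+1}\quad(z>0),\qquad
\mathcal T_{x,x+z}+\sum_{i=z}^{-1}\mathcal T_{x+i,x+i+1}\quad(z<0).
\]
In the adjoints of these expressions the multiplication terms cancel. Hence each term and its adjoint vanish on the range of $E_{x,r_*}$ if $r_*$ is large.

(b) Set $\nabla f=(\Pi_yf)_y$ and $\mathcal E(f)=\sum_x\|S_{x,x+1}f-f\|^2$. A permutation of a bounded block is a product of boundedly many nearest neighbor exchanges. Thus
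\[
|\langle f,Vf\rangle|\le C\|\nabla f\|^2\le C\mathcal E(f).
\]
A nearest neighbor exchange is in turn a product of boundedly many exchanges at distances in the support of $p$. Thus $-\Re\langle f,\cL f\rangle\ge c\,\mathcal E(f)$, and the same holds for $\cL_0$. It follows that $\cL_0+zV$ is dissipative for $z$ in an open complex rectangle $U\supset[0,1]$ which depends only on the rates.

Let $\varphi$ map the unit disc conformally onto $U$, with $\varphi(0)=0$. The Taylor coefficients of $\zeta\mapsto e^{t(\cL_0+\varphi(\zeta)V)}$ have norm at most one. For $i\ge1$ the $i$th one is a linear combination of $D_1(t),\dots,D_i(t)$ with coefficients at most $C^i$. Truncate the series at order $n$ and put $\zeta=\varphi^{-1}(1)$.
\end{proof}

\subsection{Weights and locality}
Let $|h|_\circ=\sup h-\inf h$. A function $W$ of $\eta$ with values in $[T^{-C},T^C]$ is \emph{$\sigma$-slow} if $W(h')\le e^{|h-h'|_\circ/\sigma}W(h)$ for all $h,h'$. Translates are denoted by $W_x(h)=W(h(x+\cdot))$.

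An operator $\sA$ is \emph{$(t;\ell,\sigma)$-local} if the following operators have negligible norm from $L^\infty$ to $L^2$:
\begin{itemize}
\item[(i)] $\Pi_{x,r}\,\sA\,E_{x+vt,r+\ell}$, for all $x$ and all $r<N/2-\ell$;
\item[(ii)] $1_S\,\sA\,1_{S'}$, for all sets $S,S'$ of particle configurations such that $|h-h'(\cdot+vt)|_\circ>\sigma$ whenever $h\in S$ and $h'\in S'$.
\end{itemize}
Under composition the three parameters add, and each error is multiplied by norms of the other factors. By Lemma~\ref{pert}(a), $V$ is $(0;C,C)$-local with zero error.

\begin{lem}\label{transfer}
Let $\sA$ be $(t;\ell,\sigma)$-local, $W$ be $\sigma$-slow and $L\sqrt r\le\sigma$. Let $\sB$ be either $w\Pi_{x,r}$, with a function $0\le w\le T^C$, or $(\Pi_y)_{|y-x|\le r/2}$, with $r\ge2r_*$. If $\|\sB\sA\|_\sharp\le\gamma$, then
\[
\|W_x\sB\sA f\|\le C\gamma\,\|W_{x+vt}\Pi_{x+vt,r+\ell}f\|+\oo.
\]
\end{lem}
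\begin{proof}
Since $\sB=\sB\Pi_{x,r}$, by (i) we may replace $f$ with $\tilde f=\Pi_{x+vt,r+\ell}f$. Let $S_i=\{e^i\le W_x<e^{i+1}\}$ and $S_i'=\{e^{i-3}\le W_{x+vt}<e^{i+4}\}$. A resampling inside $B(x,r)$ moves $h$ by at most $\sigma$ in $|\cdot|_\circ$, w.o.p. So (ii) gives $1_{S_i}\sB\sA\tilde f=1_{S_i}\sB\sA1_{S_i'}\tilde f+\oo$. Hence
$\|W_x\sB\sA\tilde f\|^2\le C\gamma^2\sum_ie^{2i}\|1_{S'_i}\tilde f\|^2+\oo$, which is the claim.
\end{proof}

\section{TASEP}\label{STASEP}
We use two known facts about TASEP on $\Z$.
\begin{itemize}
\item[(F1)] Uniformly for $\rho$ in compact subsets of $(0,1)$ and for $t,u\ge1$, the probability that $h_t(vt)$ deviates from its mean by more than $ut^{1/3}$ is at most $Ce^{-cu}$. See~\cite{BFP} for fixed $\rho$ and~\cite{LS} for uniform constants.
\item[(F2)] For densities $\rho_1<\rho_2$, the basic coupling has an invariant measure $(\eta^1,\eta^2)$ with Bernoulli marginals under which $(\eta^1(y))_{y\ge x}$ is independent of $(\eta^2(y))_{y<x}$, for each $x$. Indeed, by~\cite[Theorem~2.1]{FM}, $\eta^1$ is the departure process of a queue which runs from right to left with services $\eta^2$.
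\end{itemize}

\subsection{Locality}
Put a rate one Poisson clock at each site. When the clock at $x$ rings, $h(x)$ is replaced by $\min\{h(x-1),h(x+1)\}+1$. Let $d(y,s;x,t)$ be the least number of jumps of a nearest neighbor path from $(y,s)$ to $(x,t)$ which is never at a site when its clock rings. Induction over the rings gives the known formula (see, e.g.,~\cite{DV})
\begin{equation}\label{var}
h_t(x)=\min_y\{h_s(y)+d(y,s;x,t)\}.
\end{equation}
In particular, the supremum distance between two solutions with the same clocks does not increase. By a \emph{stationary TASEP} we mean a solution with Bernoulli initial height and with clocks independent of it. Several of them may be coupled in any way.

\begin{lem}\label{loc}
For a stationary TASEP the following holds w.o.p., for all $x$ and $t$.

(a) $|h_t(x)-h_0(x-vt)-\frac12(1+v^2)t|\le\sigma_t/2$.

(b) Every minimizing path for $h_t(x)$ stays within $\ell_t/2$ of the line $s\mapsto x-v(t-s)$.

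\noindent Hence two stationary TASEPs w.o.p.\ agree at $(x,t)$ whenever their initial heights and clocks agree within distance $\ell_t$ of that line. Also, $P_t$ is $(t;\ell_t,\sigma_t)$-local with tiny errors.
\end{lem}
\begin{proof}
Let $\Delta=x-y-v(t-s)$. By (F1), Hoeffding's inequality and a union bound, w.o.p.
\begin{equation}\label{fluct}
\bigl|h_t(x)-h_s(y)-v(x-y)-\tfrac12(1-v^2)(t-s)\bigr|\le CL^{1/3}\bigl((1+t-s)^{1/3}+|\Delta|^{1/2}\bigr)
\end{equation}
for all $s\le t$ and $|x-y|\le N/4$. This gives (a).

Let $h^\pm$ be stationary solutions with the same clocks and slopes $v\pm\delta$, where $\delta=c(1+t)^{-1/3}$. If a minimizing path for $h_t(x)$ visits $(y,s)$, then
\[
h_t(x)-h_s(y)=d(y,s;x,t)\ge h^\pm_t(x)-h^\pm_s(y).
\]
As long as $|x-y|\le N/4$, applying \eqref{fluct} to the three solutions gives
\[
\delta|\Delta|\le\tfrac12\delta^2t+CL^{1/3}\bigl((1+t)^{1/3}+|\Delta|^{1/2}\bigr).
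\]
Thus $|\Delta|\le CL^{2/3}(1+t)^{2/3}$. The path moves by unit steps, so it never leaves this region, and (b) follows. For property (i), compare the evolutions of $h$ and of its resampling under the same clocks. Property (ii) follows from (a).
\end{proof}

\subsection{Survival of a perturbation}
Let $b$ be an independent Bernoulli height function with $b(0)=0$. For $1\le r\le R\le T$ define
\begin{equation}\label{theta}
\theta^\pm(h)=\theta^\pm_{r,R}(h)=\Bigl(\frac rR\Bigr)^3+\E_b\exp\Bigl(-\frac1{L\sqrt r}\max_{|y|\le R}\pm\bigl[b(y)-h(y)+h(0)\bigr]\Bigr).
\end{equation}
These are soft versions of the probabilities that $h-h(0)$ stays above $b$, respectively below $b$. They are $L\sqrt r$-slow, and the reflection exchanges them. By Lemma~\ref{wedge},
\begin{equation}\label{mom}
\nu(\theta^\pm)\lesssim\frac rR,\qquad\nu\bigl((\theta^\pm)^2\bigr)\lesssim\Bigl(\frac rR\Bigr)^{3/2},\qquad\nu(\theta^+\theta^-)\lesssim\Bigl(\frac rR\Bigr)^3,
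\end{equation}
and $\theta^+(h)\theta^-(h)\le CL^2r/R$ for every real function $h$.

The next proof uses the comparison with stationary solutions of~\cite{CP}, with independent walks on the two sides as in~\cite{BBS}.

\begin{lem}\label{surv}
Let $s=L^6R^{3/2}$. Let $h$ be Bernoulli, let $h'$ be its resampling in $B(x,r)$, and evolve both with the same clocks. Then $\cA=\{h_s\ne h_s'\}$ satisfies $\Pb(\cA\mid h,h')\le C\theta_x^+(h)$. For the time reversed TASEP the same holds with $\theta^-$.
\end{lem}
\begin{proof}
Only clocks within distance $O(T)$ of $x$ matter, so we may argue on $\Z$. Write $d(y,z)=d(y,0;z,s)$. On $\cA$, pick $z$ with $h_s(z)\ne h_s'(z)$. The smaller of these two heights has a minimizer $y\in B(x,r)$ in \eqref{var}. Hence $|z-x-vs|\le2\ell_s$ w.o.p., and
\begin{equation}\label{nearmin}
h(y')+d(y',z)\ge h(y)+d(y,z)-2\|h-h'\|_\infty\qquad\text{for all }y'.
\end{equation}

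Let $\delta=4\ell_s/s\le C/(L\sqrt R)$. Take an independent pair $\beta^\pm$ with slopes $-v\pm\delta$, coupled as in (F2), and put
\[
b^\pm(y)=\min_{z'}\{d(y,z')+\beta^\pm(z')\}.
\]
This is TASEP run with the clocks in reverse order. So $(b^+,b^-)$ again has the law in (F2), and it is independent of $(h,h')$.

Let $y\le y'\le x+R$. By Lemma~\ref{loc}(b), a minimizer $z'$ for $b^+(y')$ satisfies $z'\le y'+vs-\delta s+\ell_s\le z$. Paths from $y$ to $z$ and from $y'$ to $z'$ must therefore meet. Exchanging their ends gives
\[
d(y',z)-d(y,z)\le d(y',z')-d(y,z')\le b^+(y')-b^+(y).
\]
The same holds with $b^-$ for $x-R\le y'\le y$.

Define $b(u)=b^+(x)-b^+(x+u)$ for $u\ge0$, and $b(u)=b^-(x)-b^-(x+u)$ for $u\le0$. The oscillations of $h+b^\pm$ and of $h-h'$ on $B(x,r)$ are $O(L^{1/3}\sqrt r)$ w.o.p. Thus \eqref{nearmin} implies
\[
b(u)-h(x+u)+h(x)\le L\sqrt r\qquad\text{for }|u|\le R.
\]
By (F2), $b$ has independent increments, with mean $v-\delta$ on the right and $v+\delta$ on the left. Since $\delta\sqrt R\le C/L$, its density on $[-R,R]$ with respect to $\nu$ is at most $2$ w.o.p. The claim follows from \eqref{theta}.
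\end{proof}

In the situation of Lemma~\ref{surv}, let
\begin{equation}\label{box}
\cR=\{(y,u):0\le u\le s,\ |y-x-vu|\le r+2\ell_s\}.
\end{equation}
Let $\hat\cA$ be defined like $\cA$, but with the clocks outside $\cR$ replaced by independent ones. Lemma~\ref{loc} shows that $\cA$ and $\hat\cA$ coincide w.o.p.

\subsection{Smoothing}
We shall use the following observation twice. Given a space-time region $\cR$, let $f_\cR(h)$ be the conditional expectation of $f(h_s)$, for $h_0=h$, given the clocks in $\cR$. Its mean is $P_sf(h)$. Call its variance $\mathsf v_\cR(h)$. If $f_\cR(h)=f_\cR(h')$ with probability $\pi$, then
\begin{equation}\label{doeblin}
\pi\,|P_sf(h)-P_sf(h')|^2\le2\mathsf v_\cR(h)+2\mathsf v_\cR(h').
\end{equation}
For a family of disjoint regions, orthogonality gives
\begin{equation}\label{bessel}
\sum_\cR\nu(\mathsf v_\cR)\le\|f\|^2-\|P_sf\|^2.
\end{equation}

Let $n\le T$ be a power of two. Let $\cN_0$ and $\cN_1$ be the conditional expectations given the heights on $2n\Z$ and on $n+2n\Z$, respectively. Set $\cN=\cN_0\cN_1$.

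\begin{lem}\label{poinc}
Let $s=L^{12}n^{3/2}$. Up to a tiny multiple of $\|f\|_\infty^2$,
\[
\|(1-\cN)P_sf\|^2\lesssim\|f\|^2-\|P_{2s}f\|^2.
\]
\end{lem}
\begin{proof}
It suffices to treat $\cN_0$, since $\cN_1$ is its translate. Let $u=P_sf$, and let $\mathcal D$ be the right hand side. Use $\theta^\pm$ with $r=n$ and $R=L^4n$.

Let $h^\circ$ be the linear interpolation of $h|_{2n\Z}$. At the center $x$ of each block we have $\theta_x^+(h^\circ)\theta^-_x(h^\circ)\le CL^{-2}$. Give the block type $+$ if $\theta^+_x(h^\circ)\le\theta_x^-(h^\circ)$, and type $-$ otherwise. The types depend only on $h|_{2n\Z}$, and given these heights the blocks are independent. So $\cN_0=E_+E_-$, where $E_\pm$ resamples all blocks of type $\pm$.

Consider a block of type $+$. Since $|h-h^\circ|_\circ\le L\sqrt n$ w.o.p., Lemma~\ref{surv} gives $\Pb(\cA\mid h,h')\le1/4$. Let $q$ be the probability of $\cA$ given also the clocks in the region \eqref{box}. Comparison with $\hat\cA$ shows that $q(1-q)$ is tiny. On the event $q\le1/2$, which has conditional probability at least $1/2$, the difference $f_\cR(h)-f_\cR(h')$ is therefore tiny. So \eqref{doeblin} holds with $\pi=1/2$, up to tiny errors.

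The regions \eqref{box} split into $\lesssim1$ disjoint families. The Efron-Stein inequality, applied given $h|_{2n\Z}$, and \eqref{bessel} now yield $\|(1-E_+)u\|^2\lesssim\mathcal D$.

For blocks of type $-$ use the time reversed process and $\tilde u=P_s^*P_su$. The same argument gives $\|(1-E_-)\tilde u\|^2\lesssim\|P_su\|^2-\|\tilde u\|^2$. Since $\langle u,\tilde u\rangle=\|P_su\|^2$,
\[
\|u-\tilde u\|^2+\bigl(\|P_su\|^2-\|\tilde u\|^2\bigr)=\|u\|^2-\|P_su\|^2\le\mathcal D,
\]
and both terms on the left are non-negative. Hence $\|(1-E_-)u\|^2\lesssim\mathcal D$ as well.
\end{proof}

For a large integer $m_0\lesssim1$, independent of $n$, write $P_{m_0s}=X+Y$ with
\begin{equation}\label{XY}
Y=\frac1{m_0}\sum_{j=1}^{m_0}P_{(m_0-j)s}\,\cN P_{js}.
\end{equation}
Apply Lemma~\ref{poinc} to $P_{(j-1)s}f$ and sum over $j$. The right hand sides telescope, so $m_0$ can be chosen such that
\begin{equation}\label{X}
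\|Xf\|\le\tfrac12\|f\|+\text{tiny}\cdot\|f\|_\infty,\qquad\|Xf\|_\infty\le2\|f\|_\infty.
\end{equation}
Let $i_0=\lceil\Lambda^2\rceil$, and fix $C_0$ with $i_0m_0s\le L^{C_0}n^{3/2}$. The identity
\[
P_{m_0s}^{\,i_0}=\sum_{i<i_0}P_{m_0s}^{\,i_0-1-i}\,YX^i+X^{i_0}
\]
gives the following decomposition.

\begin{cor}\label{decomp}
If $t\ge L^{C_0}n^{3/2}$, then $P_tf=\sum_\alpha P_{t_\alpha}\cN f_\alpha+\oo$, with $\lesssim1$ terms. Here $t_\alpha\le L^{C_0}n^{3/2}$, $\sum_\alpha\|f_\alpha\|\le2\|f\|+\oo$ and $\|f_\alpha\|_\infty\le2^{i_0}\|f\|_\infty$.
\end{cor}

\subsection{The gradient estimate}
\begin{prop}\label{key}
There is a constant $C_1$ with the following property. Let $1\le r\le R$ and $t\ge L^{C_1}R^{3/2}$. Let $0\le w\le T^C$ be a function of the increments in $[-R,R]$, and set $\mu=\nu\bigl((w\theta_{r,R}^+)^2\bigr)$. Then
\begin{equation}\label{keyeq}
\|w_x\Pi_{x,r}P_tf\|^2\lesssim\frac rR\,\mu\|f\|^2+\oo,\qquad\sum_x\|w_x\Pi_{x,r}P_tf\|^2\lesssim r\mu\|f\|^2+\oo.
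\end{equation}
The same holds for $P_t^*$ with $\theta^-$.
\end{prop}
\begin{proof}
Let $s=L^6R^{3/2}$, and let $n$ be the power of two closest to $L^{C_2}R$, with $C_2\ge2$ chosen below. We then take $C_1$ so large that Corollary~\ref{decomp} applies to $P_{t-s}$. It suffices to prove \eqref{keyeq} for $u=P_{\hat t}\,\cN f$ in place of $P_tf$, where $s\le\hat t\le s+L^{C_0}n^{3/2}$.

We couple four stationary TASEPs up to time $\hat t$:
\begin{itemize}
\item $h$, the reference process;
\item $h'$, started from $h_0$ resampled in $B(x,r)$, with the same clocks;
\item $h''$, started from $h_0$ resampled in $B(x,L^2R)$, with the same clocks;
\item $\hat h$, started from $h_0$, with the clocks in the region \eqref{box} replaced by independent ones.
\end{itemize}
By Lemma~\ref{loc}, at time $\hat t$ they w.o.p.\ agree outside $J=B(x+v\hat t,L^2R+3\ell_{\hat t})$. This interval has length at most $Mn$, where $M=L^C$ can be chosen independently of $C_2$.

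Use Lemma~\ref{loc}(a) at time $s$ for $\hat h$, and the contraction property for all three comparisons. It follows that $h'_{\hat t}$ is within $L\sqrt r$ of $h_{\hat t}$, and that $h''_{\hat t}$ and $\hat h_{\hat t}$ are within $L^4\sqrt R$ of it. Choose $C_2$ such that $L^4\sqrt R\le\sqrt n/(LM)$. Then Lemma~\ref{lip} applies to each of these pairs. With $F=F_J$ from that lemma,
\[
|\Pi_{x,r}u|(h_0)\le\E\bigl[1_\cA\,|\cN f(h_{\hat t})-\cN f(h'_{\hat t})|\bigm|h_0\bigr]\lesssim\sqrt{r/R}\ \E\bigl[1_{\hat\cA}\,F(\hat h_{\hat t})\bigm|h_0\bigr].
\]
Given $h_0$, the event $\hat\cA$ and the process $\hat h$ are functions of disjoint sets of independent variables. Lemma~\ref{surv} and Jensen's inequality give
\[
|\Pi_{x,r}u|^2\lesssim\frac rR\,(\theta_x^+)^2H,\qquad H=P_{\hat t}(F^2).
\]
Comparing with $h''$ we get $H\le4E_{x,L^2R}H$. By Lemma~\ref{ensembles}, $E_{x,L^2R}[(w_x\theta_x^+)^2]\le C\mu$. Since $E_{x,L^2R}$ is self-adjoint and $\nu$ is invariant,
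\[
\|w_x\Pi_{x,r}u\|^2\lesssim\frac rR\,\mu\,\nu(F_J^2).
\]
Finally, $\nu(F_J^2)\le\|f\|^2$. As $x$ varies, the intervals $J$ split into $\lesssim R$ families with mutual distances larger than $4n$. So Lemma~\ref{lip} also gives $\sum_x\nu(F_J^2)\lesssim R\|f\|^2$.
\end{proof}

\begin{cor}\label{grad}
For $t\ge L^{C_1}r^{3/2}$,
\begin{equation}\label{ext}
\sum_x\|\Pi_{x,r}P_tf\|^2\lesssim r^{5/2}t^{-1}\|f\|^2+\oo.
\end{equation}
For all $t$ we have $\|\nabla P_t\|_\sharp\lesssim\bar t^{\,-1/2}$, where $\bar t=t+1/N$. The same holds for $P^*$.
\end{cor}
\begin{proof}
Take $w=1$ and $R=(t/L^{C_1})^{2/3}$ in \eqref{keyeq}, and use \eqref{mom}. With $r=r_*$ this gives the second claim for $t\ge L^C$.

Now let $t\le1$. Two heights which differ only at $x$ coalesce if the clock at $x$ rings in $[0,t]$ and those at $x\pm1$ do not. So \eqref{doeblin} and \eqref{bessel}, applied to these three clocks, give $\mathcal E(P_tf)\le Ct^{-1}\|f\|^2$. Together with $\|\nabla\|^2\le N$ and the semigroup property, this covers $t\le L^C$.
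\end{proof}

\section{Finite range exclusion}
\subsection{Locality}
\begin{lem}\label{locQ}
The operator $Q_t$ is $(t;\Lambda^3\ell_t,\Lambda^3\sigma_t)$-local. So is every product $P_{t_0}V\cdots VP_{t_j}$ with total time $t$ and $j\le\Lambda^2$. For $|x-vT|\le AT^{2/3}$, the probability $\Pb(|h_T(x)-\E h_T(x)|>L^2T^{1/3})$ is negligible.
\end{lem}
\begin{proof}
For the products, compose the bounds of Lemma~\ref{loc}. The tiny errors are multiplied by at most $T^{Cj}\le e^{C\Lambda^3}$ and remain tiny. The statement for $Q_t$ then follows from \eqref{resum} with $n=\lfloor\Lambda^2\rfloor$.

By Lemma~\ref{pert}(a), the kernel of $D_j(T)$ is bounded by $T^{Cj}$ times that of a stationary TASEP interrupted by $j$ resamplings of bounded blocks. For this process the deviation in question has tiny probability, by \eqref{fluct}. The coefficients in \eqref{resum} do not depend on $k$. Fourier inversion therefore shows that each deviating value of $h_T(x)$ has negligible probability under $\Pb$. Deviations larger than $CT$ are excluded by Poisson tail bounds.
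\end{proof}

\subsection{A first comparison}
\begin{prop}\label{weak}
For $T^\e\le t\le T$ we have $\|Q_t-P_t\|_\sharp\le e^{-c\Lambda^{1/3}}$.
\end{prop}
\begin{proof}
Use \eqref{resum} with $n=\lfloor\Lambda^{1/3}\rfloor$. It suffices to show
\begin{equation}\label{Dj}
\|D_j(t)\|_\sharp\le L^{Cj}e^{-c\Lambda^{2/3}},\qquad1\le j\le n.
\end{equation}

\emph{Step 1: a bound without gain.} We have $V=\nabla^*\operatorname{diag}(V_y)\nabla$. Split each inner factor $P_{t_i}$ into two halves. Corollary~\ref{grad} then bounds the integrand of $D_j(t)$ by $L^{Cj}\beta$, where
\[
\beta=\bar t_0^{\,-1/2}\,\bar t_1^{\,-1}\cdots\bar t_{j-1}^{\,-1}\,\bar t_j^{\,-1/2}.
\]
The largest time is at least $t/(j+1)$. Integrating over the others gives $\int\beta\le L^{Cj}$. The region $\min(t_0,t_j)\le t^{1/2}$ contributes at most $L^{Cj}t^{-1/4}$, so we may assume $t_0,t_j>t^{1/2}$.

\emph{Step 2: a gap between scales.} Let $M=t^{1/(4j+8)}\ge e^{c\Lambda^{2/3}}$. One of the $j+2$ intervals $(\tau,M\tau]$, with $\tau=t^{1/4}M^i$ and $0\le i\le j+1$, contains none of the times. Both $t_0$ and $t_j$ exceed $M\tau$. So there are indices $a<b$ such that $t_a,t_b>M\tau$, while $t_i\le\tau$ for $a<i<b$. Put
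\[
Z=P_{t_{a+1}}V\cdots P_{t_{b-1}}VP_\tau,\qquad\gamma=L^{Cj}\prod_{a<i<b}\bar t_i^{\,-1},
\]
with $Z=P_\tau$ if $b=a+1$. Then $\|\nabla Z\|_\sharp\le\gamma\tau^{-1/2}$. We claim that
\begin{equation}\label{two}
\|P_{t_a/2}P_\tau VZP_{t_b/2}\|_\sharp\lesssim M^{-1/2}\gamma\,(t_at_b)^{-1/2}.
\end{equation}
The leftover factors $P_{t_a/2-\tau}$ and $P_{t_b/2-\tau}$, and all other factors, are estimated as in Step 1. Thus \eqref{two} improves the bound on the integrand by $M^{-1/2}$ and proves \eqref{Dj}.

\emph{Step 3: proof of \eqref{two}.} Set
\[
r=L^2\tau^{2/3},\quad\tau_1=M^{1/2}\tau,\quad R=(\tau_1/L^{C_1})^{2/3},\quad w=(\theta^-_{3r,R}/\theta^+_{3r,R})^{1/2}.
\]
The weights $w^{\pm1}$ are $L\sqrt{3r}$-slow. Let $u=P_{t_b/2}f$, $u^*=P^*_{t_a/2}g$ and $\nabla^x=(\Pi_y)_{|y-x|\le r}$. Since $w_xV_yw_x^{-1}$ is bounded,
\[
|\langle u^*,P_\tau VZu\rangle|\le\frac Cr\sum_x\|w_x^{-1}\nabla^xP_\tau^*u^*\|\,\|w_x\nabla^xZu\|.
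\]
Apply Lemma~\ref{transfer} to both factors, with blocks of radius $2r$. The required locality is given by Lemma~\ref{locQ}. Up to negligible errors, the last expression is
\begin{equation}\label{CS}
\lesssim\frac\gamma\tau\Bigl(\frac1r\sum_x\|w_x^{-1}\Pi_{x,3r}u^*\|^2\Bigr)^{1/2}\Bigl(\frac1r\sum_x\|w_x\Pi_{x,3r}u\|^2\Bigr)^{1/2}.
\end{equation}
Write $u=P_{\tau_1}u'$. We have $\nu((w\theta^+)^2)=\nu(\theta^+\theta^-)\lesssim(r/R)^3$. Proposition~\ref{key} and property (i) give
\[
\|w_x\Pi_{x,3r}u\|^2\lesssim(r/R)^4\,\|\Pi_{x+v\tau_1,2\ell_{\tau_1}}u'\|^2+\oo.
\]
Since $t_b\ge M^{1/2}\tau_1$, we can sum over $x$ using \eqref{ext}. This yields
\[
\frac1r\sum_x\|w_x\Pi_{x,3r}u\|^2\lesssim\frac{r^3}{R^{3/2}t_b}\|f\|^2+\oo\lesssim M^{-1/2}\frac\tau{t_b}\|f\|^2+\oo.
\]
The same holds for $u^*$ with $w^{-1}$ and $t_a$, because $\nu((w^{-1}\theta^-)^2)=\nu(\theta^+\theta^-)$. Inserting both bounds in \eqref{CS} gives \eqref{two}.
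\end{proof}

\subsection{Regularity at all scales}
Let $K=e^{\Lambda^{1/4}}$, and define
\[
r_j=T^\e K^j,\quad s_j=r_{j+1}^{3/2}/L^3,\quad R_j=(s_j/L^{C_1})^{2/3},\quad\theta_j^\pm=\theta^\pm_{r_j,R_j},\quad S_j=\sum_{i<j}s_i.
\]
Then $r_j\le R_j\le r_{j+1}$ and $K\lesssim R_j/r_j$. For integers $0\le I\le J$ with $S_J\le T$, set
\[
W=\prod_{j<J}w_j,\qquad w_j=\begin{cases}(\theta_j^-/\theta_j^+)^{1/2},&j<I,\\(\theta_j^+)^{-1/2},&I\le j<J.\end{cases}
\]

\begin{prop}\label{reg}
Let $|f|\le1$, $t\ge S_J$ and $t'\ge S_I$. Then for all $y$,
\begin{align}
\|W_y\Pi_{y,r_0}Q_tf\|&\le T^{o(1)}K^{-2I-(J-I)},\label{long}\\
\|W_y^{-1}\Pi_{y,r_0}P^*_{t'}f\|&\le T^{o(1)}K^{-2I-(J-I)/2}.\label{short}
\end{align}
The same holds if $Q$ is exchanged with $P^*$ and $\theta^+$ with $\theta^-$.
\end{prop}
\begin{proof}
By Proposition~\ref{key} and \eqref{mom}, $\|(w_j)_x\Pi_{x,r_j}P_{s_j}\|_\sharp\lesssim\gamma_j$, where $\gamma_j=K^{-2}$ for $j<I$ and $\gamma_j=K^{-1}$ for $j\ge I$. Moreover $w_j\le CK^{3/2}$, and $K^{3/2}e^{-c\Lambda^{1/3}}\le K^{-2}$. By Proposition~\ref{weak}, the same bound therefore holds with $Q_{s_j}$ in place of $P_{s_j}$.

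The product $W^{j+1}=\prod_{j<i<J}w_i$ is $\frac12L\sqrt{r_{j+1}}$-slow. By Lemma~\ref{locQ}, $Q_{s_j}$ is $(s_j;\frac12r_{j+1},\frac12L\sqrt{r_{j+1}})$-local. Lemma~\ref{transfer} gives
\begin{equation}\label{step}
\|W_x^j\Pi_{x,r_j}Q_{s_j}f\|\le L^C\gamma_j\,\|W^{j+1}_{x+vs_j}\Pi_{x+vs_j,r_{j+1}}f\|+\oo.
\end{equation}
Iterate this for $j=0,\dots,J-1$. All functions that occur are bounded by one. Since $J\le\Lambda^{3/4}$, we have $L^{CJ}=T^{o(1)}$, and \eqref{long} follows.

For \eqref{short}, perform the first $I$ steps with $P^*$ and the weights $w_j^{-1}$. What remains is at most
\[
2\,\nu\Bigl(\prod_{I\le j<J}\theta_j^+\Bigr)^{1/2}.
\]
In each $\theta_j^+$, replace the increments in $[-r_j,r_j]$ by fresh independent ones. This changes $\theta_j^+$ by at most a factor $e$, w.o.p. It makes the factors independent, because $R_{j-1}\le r_j$. By \eqref{mom}, the expectation is at most $L^{CJ}K^{-(J-I)}$.

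The exchanged statement is proved in the same way, since the one-step bound is available for both $Q$ and $P^*$.
\end{proof}

\subsection{Comparison of the laws (Result~\ref{R1})}
\begin{prop}\label{main}
Let $f,g\in\mathcal H_k$ be bounded by one, each depending on boundedly many heights. Then $|\langle g,(Q_T-P_T)f\rangle|\le T^{-1+5\e}$.
\end{prop}
\begin{proof}
By Duhamel's formula,
\[
\langle g,(Q_T-P_T)f\rangle=\int_0^T\sum_y\langle P_\tau^*g,V_yQ_{T-\tau}f\rangle\,\dx\tau.
\]
Let $\tau\le T/2$. Choose $I$ and $J$ maximal with $S_I\le\tau$ and $S_J\le T/2$. Then
\begin{equation}\label{IJ}
1+\tau\le r_{I+1}^{3/2},\qquad T/2\le r_{J+1}^{3/2}.
\end{equation}
By locality, $\Pi_yP_\tau^*g$ is negligible for all but $\lesssim(1+\tau)^{2/3}\le r_{I+1}$ sites $y$. For the remaining sites use that $V_y=\Pi_{y,r_0}V_y\Pi_{y,r_0}$ and that $W_yV_yW_y^{-1}$ is bounded. Proposition~\ref{reg} gives
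\[
|\langle P_\tau^*g,V_yQ_{T-\tau}f\rangle|\le T^{o(1)}K^{-4I-3(J-I)/2}.
\]
By \eqref{IJ}, the sum over $y$ is at most
\[
T^{\e+o(1)}K^{-3I/2}K^{-3J/2}\le\frac{T^{4\e+o(1)}}{(1+\tau)\,T}.
\]
For $\tau>T/2$, the exchanged form of Proposition~\ref{reg} and the locality of $Q_{T-\tau}$ give the same bound with $T-\tau$ in place of $\tau$. Now integrate over $\tau$.
\end{proof}

\begin{lem}\label{highk}
Let $T^{-1/3+\e}\le|k|\le\pi/2$. Let $f\in\mathcal H_k$ be bounded by one and depend only on the heights in an interval of length $O(T^{2/3})$. Then $\|Q_Tf\|$ and $\|P_Tf\|$ are negligible.
\end{lem}
\begin{proof}
Let $n$ be the largest power of two with $L^{C_0}n^{3/2}\le T$. Use the splitting $P_{m_0s}=X+Y$ of \eqref{XY}. Let $u=Q_\tau f$ with $\tau\le T-m_0s$.

By property (i), each $P_{js}u$ with $j\le m_0$ is within negligible distance of a function of the heights in an interval of length $\lesssim n$. For such a function $u'$, the last part of Lemma~\ref{lip} gives
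\[
|e^{2\I k}-1|\,\|\cN u'\|=\|\cN u'(\cdot+2)-\cN u'\|\lesssim n^{-1/2}\|u'\|+\oo.
\]
Hence $\|Yu\|\le T^{-\e/2}\|u\|+\oo$. With \eqref{X} and Proposition~\ref{weak} we obtain $\|Q_{m_0s}u\|\le\frac34\|u\|+\oo$. Iterate this $i_0$ times. The statement for $P$ is the special case $V=0$.
\end{proof}

\begin{proof}[Proof of Result~\ref{R1}]
Let $\psi$ be the indicator of a pattern of $\eta(-m),\dots,\eta(m)$. Let $\phi$ be a function of the differences $h(x_i)-h(x_1)$, with $|\phi|\le1$. Put $g_k=e^{\I kh(0)}\psi$ and $f_k=e^{\I kh(x_1)}\phi$. For $n\equiv x_1$ mod $2$,
\[
\E\bigl[\psi(\eta_0)\phi(h_T)1_{\{h_T(x_1)=n\}}\bigr]=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{-\I kn}\langle g_k,Q_Tf_k\rangle\,\dx k.
\]
The same formula holds for $\E^0$ with $P_T$. By Proposition~\ref{main} and Lemma~\ref{highk}, the two expectations differ by $O(T^{-4/3+6\e})$, uniformly in $n$ and $\phi$. This gives \eqref{pointwise}, since $\e$ is arbitrary.

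By Lemma~\ref{locQ}, only $\lesssim T^{1/3}$ values of $n$ matter. Choose the optimal $\phi$ for each $n$ and each pattern, and sum. This gives the bound in total variation.
\end{proof}

\subsection{On the moments and the optimality (Results~\ref{R3} and~\ref{R4})}
The means agree exactly. By Lemma~\ref{locQ} and Poisson tail bounds, the centered height can be truncated at $L^2T^{1/3}$ with a negligible change of its moments. So Result~\ref{R3} follows from Result~\ref{R1}.

\begin{proof}[Proof of Result~\ref{R4}]
Let $\mathsf V_x(t)=\Var h_t(x)$ and $j_x=\eta(x-1)(1-\eta(x))$, and let $\Delta$ be the lattice Laplacian. For PASEP, $\cL h(x)=2j_x+q\Delta h(x)$. At density $1/2$ the height $h(x)$ jumps by $\pm2$ at mean rate $(1+2q)/4$, and $2\Cov(h(x),\Delta h(x))=\Delta\mathsf V_x-2$. Therefore
\begin{equation}\label{sumrule}
\partial_t\mathsf V_x=1+4\Cov\bigl(h_t(x),j_x(\eta_t)\bigr)+q\Delta\mathsf V_x.
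\end{equation}
For TASEP the same identity holds with $q=0$.

Suppose that the distance in Result~\ref{R1} were $O(t^{-1-\e})$. Then the covariances in \eqref{sumrule} for the two models would differ by $o(t^{-2/3})$. The variances differ by $o(1)$. Subtracting the two identities gives
\[
\int_T^{2T}\Delta\mathsf V_x\,\dx t=o(T^{1/3})
\]
uniformly for $|x|<\lambda=\lfloor AT^{2/3}\rfloor$. Multiply by $\lambda-|x|$ and sum over $x$ to get
\[
\int_T^{2T}(\mathsf V_\lambda+\mathsf V_{-\lambda}-2\mathsf V_0)\,\dx t=o(T^{5/3}).
\]
On the other hand, $\mathsf V_0\le CT^{2/3}$ by (F1) and Result~\ref{R3}, and $\mathsf V_{\pm\lambda}^{1/2}\ge\lambda^{1/2}-\mathsf V_0^{1/2}$. For large $A$ the integrand is thus at least $T^{2/3}$, a contradiction.
\end{proof}

\section{The fitting functions (Result~\ref{R2})}
By Result~\ref{R1} it suffices to prove \eqref{fit} for TASEP, with error $O(t^{-1})$. Then \eqref{fit2} follows by taking a centered difference and using \eqref{pointwise}. We start from the exact solution, in the manner of~\cite{FS}.

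The jumps across the bond $(-1,0)$ form a stationary point process of intensity $1/4$. Under its Palm measure, the time of the $n$th subsequent jump is a last passage time $G_n$ from $(0,0)$ to $(n,n)$~\cite{BCS}. The weights are independent: zero at the origin, exponential of rate $1/2$ on the axes, and exponential of rate $1$ elsewhere. The Palm-Khinchin formula gives
\begin{equation}\label{palm}
\Pb^0(h_t(0)\ge2n)=\tfrac14\bigl(\Phi_{n-1}(t)-\Phi_n(t)\bigr),\qquad\Phi_n(t)=\int_0^t\Pb(G_n\le u)\,\dx u.
\end{equation}

Now give the site $(i,j)$ the rate $\pi_i+\pi_j$, where $\pi_0=a\in(0,1/2)$ and $\pi_i=1/2$ for $i\ge1$. The new passage time satisfies $\Pb(G_n^a\le t)/(2a)\to\Phi_n(t)$ as $a\to0$. By~\cite{BP}, $\Pb(G_n^a\le t)=\det(1-\mathcal K^a)_{L^2(t,\infty)}$ with
\[
\mathcal K^a(x,y)=\frac1{(2\pi\I)^2}\oint\!\oint\frac{e^{-zx-wy}}{z+w}\,\frac{(a+z)(a+w)}{(a-z)(a-w)}\,\varrho(z)^n\varrho(w)^n\,\dx z\,\dx w.
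\]
Here $\varrho(z)=(1+2z)/(1-2z)$, and the contours run clockwise around $a$ and $1/2$ in the right half plane. The identity
\[
\frac{(a+z)(a+w)}{(a-z)(a-w)(z+w)}=\frac1{z+w}+\frac{2a}{(a-z)(a-w)}
\]
splits off the rank one operator $2a\,\phi_a\otimes\phi_a$, where
\[
\phi_a(x)=\varrho(a)^ne^{-ax}-\frac1{2\pi\I}\oint\frac{e^{-zx}\varrho(z)^n}{z-a}\,\dx z
\]
and the last contour runs clockwise around $1/2$ only. Note that $(2a)^{-1}-\varrho(a)^{2n}\int_t^\infty e^{-2ax}\dx x\to t-4n$ as $a\to0$.

To write the limit, associate with a function $B$ the kernel $\mathcal K(x,y)=\int_0^\infty B(x+\lambda)B(y+\lambda)\dx\lambda$ and the function $\psi(x)=\int_x^\infty B$. With all operators on $L^2(s,\infty)$, define
\[
\Psi[B](s)=\det(1-\mathcal K)\Bigl(s+\int_s^\infty(2\psi-\psi^2)-\bigl\langle1-\psi,\mathcal K(1-\mathcal K)^{-1}(1-\psi)\bigr\rangle\Bigr).
\]
With $c_n=(16n)^{1/3}$, the rank one determinant formula yields
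\[
\Phi_n(t)=c_n\Psi[B_n]\Bigl(\frac{t-4n}{c_n}\Bigr),\qquad B_n(x)=\frac{c_n}{2\pi\I}\oint\varrho(z)^ne^{-z(4n+c_nx)}\dx z.
\]

We have $\log\varrho(z)-4z=\frac{16}3z^3+\frac{64}5z^5+O(z^7)$. Along the rays $z=re^{\pm\I\pi/3}$, the $r$-derivative of its real part is $-16r^2(1+2r^2)/|1-4z^2|^2$. This is negative and tends to $-2$, so these rays are paths of steep descent. Shifting their vertex to $1/c_n$ gives, uniformly for $x$ bounded below,
\[
B_n(x)=\Ai(x)-\tfrac45c_n^{-2}\Ai^{(5)}(x)+O(c_n^{-4}e^{-x}).
\]
For $B=\Ai$ the operator $1-\mathcal K$ is invertible. So $\Psi[B]$ is a smooth functional of $B$ near $\Ai$ in the norm $\sup e^x|B(x)|$, taken over a half line. Let $\Psi_0=\Psi[\Ai]$, and let $\Psi_1$ be the derivative in the direction $-\frac45\Ai^{(5)}$. Both are smooth functions of $s$, and for bounded $u=(t-4n)/c_n$,
\[
\Phi_n(t)=c_n\Psi_0(u)+c_n^{-1}\Psi_1(u)+O(t^{-1}).
\]

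Insert this in \eqref{palm} and expand around $n-\frac12$. With $c=c_{n-1/2}$ and $u=(t-4n+2)/c$, we find
\[
\Pb^0(h_t(0)\ge2n)=\Psi_0'(u)+c^{-2}\bigl(\Psi_1'+\tfrac23\Psi_0'''+\tfrac43(u\Psi_0'-\Psi_0)\bigr)(u)+O(t^{-1}).
\]
If $2n=t/2-s(t/2)^{1/3}$, then $u=s+\frac12\delta_t+\frac43s^2(4t)^{-2/3}+O(t^{-1})$. In the limit, \cite{FS} identifies $\Psi_0'=F_{\rm BR}$. This proves \eqref{fit} with
\begin{equation}\label{G}
G(s)=4^{-2/3}\Bigl(\Psi_1'+\tfrac23\Psi_0'''+\tfrac43\bigl(s^2\Psi_0''+s\Psi_0'-\Psi_0\bigr)\Bigr)(s).
\end{equation}

\appendix
\section{Random walks in wedges}
\begin{lem}\label{wedge}
The bounds \eqref{mom} hold. Moreover, $\theta^+(h)\theta^-(h)\le CL^2r/R$ for every real function $h$.
\end{lem}
\begin{proof}
Let $a=L\sqrt r$. We use $e^{-x/a}\le\sum_{j\ge1}e^{1-j}1_{\{x\le ja\}}$ for $x\ge0$. The additive term in \eqref{theta} is harmless. It thus suffices to bound the probabilities that independent Bernoulli walks $h,b,b'$, started at zero, satisfy
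\[
b\le h,\qquad\max(b,b')\le h,\qquad b\le h\le b',
\]
respectively, on $[-R,R]$ and up to a slack $ja$. The two half lines are independent.

On each half line, after subtracting the common drift, the walks are w.o.p.\ within $a$ of independent Brownian motions~\cite{KMT}. Project orthogonally to the diagonal. The three events then ask a planar Brownian motion, started at distance $O(ja)$ from the tip, to stay in a wedge of angle $\alpha=\pi$, $2\pi/3$ and $\pi/3$, respectively. This has probability at most $C(ja/\sqrt R)^{\pi/\alpha}$~\cite{Spi}. Squaring and summing over $j$ gives \eqref{mom}.

For the last claim, use $\max(b-h)+\max(h-b')\ge\max(b-b')$ and the case $\alpha=\pi$.
\end{proof}

\section{Conditioned random walks}
Let $\mathsf p_n(z)=\nu(h(n)-h(0)=z)$. Call $z$ typical if $|z-vn|\le CL^{1/3}\sqrt n$; the increments of a Bernoulli height function are typical w.o.p. For $n\ge L^2$ and typical $z$ of the right parity, the binomial formula gives
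\begin{equation}\label{binom}
\mathsf p_n(z+2)/\mathsf p_n(z)=\exp\bigl(O(L^{1/3}n^{-1/2})\bigr).
\end{equation}

\begin{lem}\label{ensembles}
If $0\le Z\le T^C$ depends only on the increments in $[x-R,x+R]$, then $E_{x,L^2R}Z\le C\nu(Z)$.
\end{lem}
\begin{proof}
Let $z$ and $z'$ be the total increments over the large and the small block, and let $n=2L^2R$. The conditional law of the small block has density $\mathsf p_{n-2R}(z-z')/\mathsf p_n(z)$ with respect to $\nu$. The denominator is the $\nu$-average of the numerator over $z'$. For typical $z$, \eqref{binom} shows that the numerator varies by a factor $\exp(O(L^{-1/3}))$ over typical $z'$. So the density is bounded w.o.p.
\end{proof}

\begin{lem}\label{lip}
Let $n\ge L^2$ and $1\le M\lesssim1$. For every $f$ and every interval $J$ of length at most $Mn$ there is a function $F_J\ge0$ of $\eta$ with the following properties.

(a) For intervals at mutual distances larger than $4n$, $\sum_J\nu(F_J^2)\le\|f\|^2$.

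(b) Let $g,g'$ be Bernoulli height functions, coupled in any way. Suppose that w.o.p.\ they agree outside $J$ and satisfy $\|g-g'\|_\infty\le\delta\le\sqrt n/(LM)$. Then
\[
|\cN f(g)-\cN f(g')|\le LM\delta n^{-1/2}F_J(g),\qquad F_J(g)\le2F_J(g').
\]

Moreover, if $f$ depends only on the heights in $J$, then $\|\cN f(\cdot+2)-\cN f\|\le LMn^{-1/2}\|f\|+\oo$.
\end{lem}
\begin{proof}
The function $\cN_1f$ depends on the heights $\xi$ at the sites $n+2n\Z$. To obtain $\cN f(g)$ one averages it over $\xi$, given $g|_{2n\Z}$. Under this conditioning the coordinates of $\xi$ are independent. In a block with end values $\alpha$ and $\beta$, the law is
\[
\mathsf p_n(\xi-\alpha)\,\mathsf p_n(\beta-\xi)/\mathsf p_{2n}(\beta-\alpha).
\]

Let $\xi_J$ be the coordinates in the closed blocks that meet $J$. Let $\Phi(\xi_J)$ be the average of $\cN_1f$ over the other coordinates, and let $F_J(g)^2$ be the variance of $\Phi(\xi_J)$. Then (a) follows by orthogonality.

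In (b), the function $\Phi$ is the same for $g$ and $g'$. By \eqref{binom}, the two laws of $\xi_J$ have a density ratio $1+O(L^{1/3}M\delta n^{-1/2})$, outside a set which is tiny for both. Subtract from $\Phi$ its mean under one of the laws and apply the Cauchy-Schwarz inequality. This gives both bounds.

If $f$ depends only on the heights in $J$, then $\cN_1f$ depends on at most $M+3$ coordinates of $\xi$. The same density ratio, with $\delta=2$, proves the last claim.
\end{proof}

\end{document}
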